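# The Capacity Region of the Two-User Gaussian Broadcast Channel with Feedback

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the capacity region of the two-user scalar Gaussian broadcast channel with noiseless feedback, for every power and every noise covariance, with private and common messages. It equals the outer bound given by Ozarow and Leung in 1984. The code is a linear feedback controller whose control signal carries a second, digital message at no extra power. The controller gives the receivers additive shares of the sum of two message symbols, and the digital message lets each receiver turn its share into its own symbol. As a consequence, for independent noises, linear-feedback codes fall strictly short of the sum capacity at every power.

## 1. Problem and result

Logarithms are natural, and $C(x)=\frac12\log(1+x)$. The channel is

$$Y_{k,i}=X_i+Z_{k,i},\qquad k=1,2.$$

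The pairs $(Z_{1,i},Z_{2,i})$ are i.i.d. centered Gaussian, with variances $N_1,N_2>0$ and covariance $K$. The messages $M_0,M_1,M_2$ are independent and uniform, with rates $R_0,R_1,R_2$. The input $X_i$ is a function of the messages and of $(Y_1^{i-1},Y_2^{i-1})$, and $\sum_{i\le n}\mathbb E X_i^2\le nP$, where $P>0$. Receiver $k$ decodes $(M_0,M_k)$ from $Y_k^n$. The capacity region is the closure of the set of rate triples achievable with vanishing average error probability.

Put $\Delta=Z_1-Z_2$ and $V=\operatorname{Var}\Delta$. If $V=0$, the outputs coincide and the region is $R_0+R_1+R_2\le C(P/N_1)$. So assume $V>0$, and define

$$w_1=\frac{N_2-K}{V},\qquad w_2=\frac{N_1-K}{V},\qquad Z_0=w_1Z_1+w_2Z_2 .$$

Then $w_1+w_2=1$, the variables $Z_0$ and $\Delta$ are independent, and

$$Z_1=Z_0+w_2\Delta,\qquad Z_2=Z_0-w_1\Delta. \tag{1}$$

Cooperating receivers would see the noise $Z_0$. Write

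$$N_0=\operatorname{Var}Z_0=\frac{N_1N_2-K^2}{V},\qquad \nu_1=N_1-N_0=w_2^2V,\qquad \nu_2=N_2-N_0=w_1^2V .$$

**Theorem.** *The feedback capacity region is the set of nonnegative triples satisfying*

$$\boxed{\,N_0\,e^{2(R_0+R_1+R_2)}+\nu_k\,e^{2(R_0+R_k)}\le P+N_k,\qquad k=1,2.\,} \tag{2}$$

*The region is unchanged if $\sum_i X_i^2\le nP$ is required almost surely.*

### Previous results

Ozarow and Leung [1] showed that feedback can enlarge the capacity region. They also obtained an outer bound by giving one receiver both outputs. This makes the channel physically degraded, in which case feedback does not help (El Gamal [2]). Giving both outputs to receiver 1 yields

$$R_1\le C(a/N_0),\qquad R_2\le C\!\left(\frac{P-a}{a+N_2}\right)\qquad\text{for some }a\in[0,P].$$

Eliminating $a$ gives (2) for $k=2$ and $R_0=0$. The converse part of the Theorem is therefore essentially theirs.

The strongest achievability results known to me are the following.

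- Kramer [3], Elia [4], and Ardestanizadeh, Minero and Franceschetti [5] developed linear-feedback codes beyond [1].
- For independent noises, Belhadj Amor, Steinberg and Wigger [6] found the exact region achievable by linear-feedback codes. They state that the capacity region is unknown. They also leave open whether the codes of [4, 5], which have the best known symmetric sum rate, are optimal.
- Gastpar, Lapidoth, Steinberg and Wigger [7] found the asymptotics of the sum capacity as $P\to\infty$. They showed that perfectly correlated noises can give prelog two.
- Nonlinear schemes appear in [8, 9, 10]. According to [6], the best known regions for this channel nevertheless come from linear schemes.

### What is new

The new result is that all of (2) is achievable. To my knowledge, the capacity region was previously known only in the physically degraded case.

For example, for independent noises of equal variance $N$, the sum capacity is

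$$C_\Sigma=\log\frac{\sqrt{9+8P/N}-1}{2}. \tag{3}$$

The table compares sum rates in bits per channel use.

| $P/N$ | No feedback | Best linear feedback [4–6] | Capacity (3) |
|---|---|---|---|
| 0.1 | 0.069 | 0.070 | 0.091 |
| 1 | 0.500 | 0.567 | 0.643 |
| 10 | 1.730 | 2.048 | 2.076 |

## 2. The two ideas

**A control signal can carry data for free.** Jahangiri and Talebi [11], building on work of Sabag and coauthors, study messages embedded in the control signal of a linear-quadratic-Gaussian loop. Their rate is a logarithmic ratio of prediction-error variances. They show that it can stay positive as the excess control cost tends to zero.

Something similar holds for a feedback code, which is itself a controller [4] whose cost is the transmit power. We run many copies of the controller in parallel, and multiply the vector of inputs by an orthogonal matrix selected by a digital message. This changes neither the power nor, in the rotated coordinates, the closed loop. A receiver identifies the matrix by comparing its output with its prediction. This works at rates below

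$$\tfrac12\log\frac{\text{output power}}{\text{prediction-error variance}}.$$

The embedding in [11] is additive rather than by rotation, and we use no theorem from that paper.

**One correction serves both receivers.** Suppose the sum $\mu_1+\mu_2$ of two message symbols is sent by a Schalkwijk–Kailath code [12] designed for cooperating receivers. The cooperative estimate is linear, so $\mu_1+\mu_2\approx f_1+f_2$, where receiver $k$ can compute $f_k$ alone. The transmitter knows $f_1$ by feedback and broadcasts

$$\mu_1-f_1\approx f_2-\mu_2 .$$

Each receiver then recovers its own symbol. We send this correction through the rotations.

Broadcasting feedback information useful to both receivers goes back to Dueck [13]; see also [8, 14, 15]. Describing Schalkwijk–Kailath codes by all-pass filters follows [4, 16].

## 3. Choice of parameters

In Sections 3–5 assume without loss of generality that $N_1\le N_2$. Then $w_1\ge\frac12$, and

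$$\kappa=w_2/w_1\in(-1,1],\qquad \nu_1=\kappa^2\nu_2,\qquad \nu_2>0.$$

Fix a nonnegative triple $R$ and put $u_j=e^{2R_j}$. Condition (2) says that $\Phi(R)\le P$, where

$$\Phi=\Phi(R)=N_0(u_0u_1u_2-1)+\max_{k=1,2}\nu_k(u_0u_k-1).$$

Define

$$c=\max\{u_0,\ 1+\kappa^2(u_0u_1-1)\},\qquad a_1=c/u_0,\qquad a_2=u_2,$$

$$\beta=\sqrt{u_0u_1/c},\qquad \gamma=\sqrt{\min(a_1,a_2)},\qquad D=u_0\max(a_1,a_2),$$

$$\sigma_1^2=\beta^2(\gamma^2N_0+\nu_1),\qquad \sigma_2^2=\beta^2\gamma^2N_0+\nu_2 .$$

Since $u_0\le c\le u_0u_1$, we have $\beta,\gamma\ge1$. Also $D\ge c\ge1$.

Put $d_k=\frac12\log(a_k/\gamma^2)\ge0$. The definitions give

$$R_1=\log\beta+\log\gamma+d_1,\qquad R_2=\log\gamma+d_2,\qquad \tfrac12\log D=R_0+\log\gamma+d_1+d_2. \tag{4}$$

In the code, the controller delivers rate $\log\beta$ to receiver 1 and creates shares at rate $\log\gamma$. The rotations carry rate $\frac12\log D$.

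**Lemma 1.**

(a) *If $\kappa=1$, then $\beta=1$. If $|\kappa|<1$, then $|\kappa|\beta<1$.*

(b) *$D(1-\kappa^2\beta^2)\ge1-\kappa^2$.*

(c) *$D\sigma_k^2\le\Phi+N_k$ for $k=1,2$.*

*Proof.* We have $c(1-\kappa^2\beta^2)=c-\kappa^2u_0u_1\ge1-\kappa^2\ge0$. With $\beta\ge1$ and $D\ge c$, this gives (a) and (b).

Next, $\beta^2\gamma^2D=u_0u_1u_2$ and $D=\max\{1+\kappa^2(u_0u_1-1),\,u_0u_2\}$. Hence

$$\Phi=N_0(u_0u_1u_2-1)+\nu_2(D-1),$$

and so $D\sigma_2^2=N_0u_0u_1u_2+\nu_2D=\Phi+N_2$. By (b),

$$D\sigma_1^2=N_0u_0u_1u_2+\nu_2\kappa^2\beta^2D\le N_0u_0u_1u_2+\nu_2(D-1+\kappa^2)=\Phi+N_1.\qquad\blacksquare$$

## 4. The controller

Identify a sequence $(\xi_t)_{t\ge0}$ with the series $\xi(z)=\sum_t\xi_tz^t$. Causal filtering is then multiplication. For a horizon $T$, write

$$\xi[z]=\sum_{t<T}\xi_tz^t.$$

Call a rational function $G$ *stable* if it has no pole in $|z|\le1$. Its coefficients then decay exponentially. The sum of their squares, $\|G\|^2$, equals the mean of $|G|^2$ on the unit circle.

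Let

$$A(z)=\frac{1-\beta z}{1-z/\beta},\qquad S(z)=\frac{1+\gamma z}{1+z/\gamma},\qquad F(z)=\frac1{w_1+w_2A(z)},$$

where $A\equiv1$ if $\beta=1$, and $S\equiv1$ if $\gamma=1$. All three functions equal 1 at $z=0$.

The filters $A$, $S$ and $1/F$ are stable, and $|A|=\beta$, $|S|=\gamma$ on the unit circle. The filter $F$ is also stable, by Lemma 1(a). Indeed, if $\kappa=1$ then $F\equiv1$. Otherwise the maximum principle gives $|w_2A|\le|w_2|\beta<w_1$ on the closed disc.

Given noise sequences with the channel's law, define the control signal

$$U=(FAS-1)Z_0+w_2(FA-1)\Delta .$$

Both filters vanish at $0$, so $U_t$ depends only on noises before time $t$. By (1) and the identity $w_2FA=1-w_1F$, the sequences $W_k=U+Z_k$ are

$$W_1=FA\,(SZ_0+w_2\Delta),\qquad W_2=F\,(ASZ_0-w_1\Delta). \tag{5}$$

Put $z_p=1/\beta$, $z_s=-1/\gamma$ and $\tau=w_2F(z_s)A(z_s)$.

**Lemma 2.**

(a) *$\mathbb E\,(F^{-1}W_k)_t^2\le\sigma_k^2$ for all $t$ and $k=1,2$.*

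(b) *$\mathbb E\,U_t^2\le\Phi$ for all $t$.*

(c) *If $\beta>1$, then $\eta_p=W_1[z_p]$ satisfies $\mathbb E\,\eta_p^2=O(\beta^{-2T})$.*

(d) *If $\gamma>1$, then $\eta_s=(1-\tau)W_1[z_s]+\tau W_2[z_s]$ satisfies $\mathbb E\,\eta_s^2=O(\gamma^{-2T})$.*

*Proof.* For stable $G$ and $H$, the variance of $(GZ_0+H\Delta)_t$ increases with $t$ to $\|G\|^2N_0+\|H\|^2V$. Since $|A|=\beta$ and $|S|=\gamma$ on the circle, (5) gives (a). It also gives $\mathbb E\,W_{k,t}^2\to\|F\|^2\sigma_k^2$.

For (b), let $P_U$ be the increasing limit of $\mathbb E\,U_t^2$. Since $U_t$ is independent of $Z_{k,t}$,

$$P_U+N_k=\|F\|^2\sigma_k^2,\qquad k=1,2.$$

Subtracting these equations and dividing by $\nu_2$ gives

$$1-\kappa^2=\|F\|^2(1-\kappa^2\beta^2).$$

If $|\kappa|<1$, Lemma 1(a,b) yields $\|F\|^2\le D$. If $\kappa=1$, then $\|F\|^2=1\le D$. In both cases $P_U+N_2\le D\sigma_2^2\le\Phi+N_2$, which proves (b).

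For (c) and (d), suppose that $G$ and $H$ are stable and both vanish at $z_*$, where $0<|z_*|<1$. The sequence $\xi=GZ_0+H\Delta$ has bounded variances, and

$$\sum_{t\ge0}\xi_tz_*^t=G(z_*)Z_0(z_*)+H(z_*)\Delta(z_*)=0,$$

with all series converging absolutely in $L^2$. Hence $\xi[z_*]=-\sum_{t\ge T}\xi_tz_*^t$ has $L^2$ norm $O(|z_*|^T)$.

Since $A(z_p)=0$ when $\beta>1$, this proves (c). For (d), use $W_1-W_2=\Delta$ to write

$$(1-\tau)W_1+\tau W_2=FAS\,Z_0+(w_2FA-\tau)\Delta .$$

When $\gamma>1$, both filters vanish at $z_s$. $\blacksquare$

We also need a standard estimate for spherical caps (compare [17]).

**Lemma 3.** *Let $\mathbf x$ be uniform on the sphere of radius $r$ about the origin of $\mathbb R^L$, with $L\ge2$. For every $\mathbf v\in\mathbb R^L$ and $0<s<r$,*

$$\Pr\{\|\mathbf x-\mathbf v\|\le s\}\le(s/r)^{L-1}.$$

*Proof.* The event is empty if $\mathbf v=0$. Otherwise it implies

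$$2\langle\mathbf x,\mathbf v\rangle\ge r^2-s^2+\|\mathbf v\|^2\ge2\|\mathbf v\|\sqrt{r^2-s^2}.$$

So the angle between $\mathbf x$ and $\mathbf v$ is at most $\phi=\arcsin(s/r)$. That has probability

$$\int_0^\phi\sin^{L-2}\theta\,d\theta\Big/\int_0^\pi\sin^{L-2}\theta\,d\theta .$$

In the numerator substitute $\sin\theta=\sin\phi\sin\psi$, with $0\le\psi\le\pi/2$. Since $\cos\theta\ge\cos\psi$, we have $d\theta\le\sin\phi\,d\psi$. The ratio is therefore at most $\sin^{L-1}\phi$. $\blacksquare$

## 5. Achievability

The function $\Phi$ is convex and $\Phi(0)=0$. So every point of (2) is a limit of points with $\Phi(R)<P$, and it suffices to treat those.

Fix $Q$ with $\Phi<Q<P$. By Lemma 1(c), we can fix $\delta>0$ such that

$$\frac{Q+N_k-\delta}{\sigma_k^2+2\delta}>D,\qquad k=1,2. \tag{6}$$

Fix also $\lambda\in(0,1)$ and an integer $B\ge1$. We show that $\frac{\lambda B}{B+1}R$ is achievable. Letting $\lambda\to1$ and $B\to\infty$ then finishes the proof.

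The code has $B+1$ *blocks*. Each block has $T$ *slots*, indexed by $t=0,\dots,T-1$. Each slot consists of $L=T^2$ consecutive channel uses, whose positions we call *lanes*. Thus $n=(B+1)T^3$, and we let $T\to\infty$. Other blocklengths are handled by padding with zeros, at a vanishing loss in rate. Constants below do not depend on $T$ or on the message values.

### 5.1 One lane of one block

We first describe a *virtual* scalar system. Let $J_p=\lceil\beta^{\lambda T}\rceil$ and $J_s=\lceil\gamma^{\lambda T}\rceil$. The lane is assigned symbols

$$\mu_p\in\{0,\dots,J_p-1\},\qquad \mu_1,\mu_2\in\{0,\dots,J_s-1\}.$$

Receiver 1 wants $\mu_p$ and $\mu_1$, and receiver 2 wants $\mu_2$.

Let $m(z)=m_0+m_1z$ be the polynomial with

$$m(z_p)=\mu_p/J_p,\qquad m(z_s)=(\mu_1+\mu_2)/J_s .$$

Since $z_s<0<z_p$ are fixed, its coefficients are uniformly bounded.

By Lemma 2(b), the deterministic sequence $p_t=\sqrt{Q-\mathbb E\,U_t^2}$ is well defined. The virtual input and outputs are

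$$x=U+p+m,\qquad y_k=x+Z_k=W_k+p+m .$$

Conditionally on the symbols, for $t\ge2$,

$$\mathbb E\,x_t^2=Q,\qquad \mathbb E\,y_{k,t}^2=Q+N_k. \tag{7}$$

**Prediction.** Define

$$\hat y_{k,t}=y_{k,t}-\big(F^{-1}(y_k-p)\big)_t .$$

The constant coefficient of $1/F$ is 1, so $\hat y_{k,t}$ is a known function of $y_{k,0},\dots,y_{k,t-1}$. The prediction error is $(F^{-1}W_k)_t+(F^{-1}m)_t$. The first term is centered, and the second decays exponentially, uniformly in the symbols. By Lemma 2(a), there is a constant $t_0\ge2$ such that, conditionally on the symbols,

$$\mathbb E\,(y_{k,t}-\hat y_{k,t})^2\le\sigma_k^2+\delta\qquad(t\ge t_0). \tag{8}$$

**The symbol $\mu_p$.** If $\beta=1$, there is nothing to decode. Otherwise

$$J_p\,(y_1-p)[z_p]=\mu_p+J_p\eta_p .$$

So rounding recovers $\mu_p$ from $y_1$ whenever $J_p|\eta_p|<\frac14$.

**The symbols $\mu_1,\mu_2$.** If $\gamma=1$, there is nothing to decode and no correction is formed. Otherwise define the shares

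$$f_1=J_s(1-\tau)\,(y_1-p)[z_s],\qquad f_2=J_s\,\tau\,(y_2-p)[z_s].$$

Each $f_k$ is a function of $y_k$ alone, and

$$f_1+f_2=\mu_1+\mu_2+J_s\eta_s .$$

The lane's *correction* $q\in\{0,\dots,2J_s-1\}$ is a nearest integer to $2(\mu_1-f_1)$, reduced modulo $2J_s$. For some $\zeta$ with $|\zeta|\le\frac14$ we then have, modulo $J_s$,

$$f_1+q/2\equiv\mu_1+\zeta,\qquad f_2-q/2\equiv\mu_2+J_s\eta_s-\zeta .$$

So rounding recovers $\mu_k$ from $(y_k,q)$, for both $k$, whenever $J_s|\eta_s|<\frac14$.

By Lemma 2(c,d) and Chebyshev's inequality, each rounding condition that is needed fails with probability exponentially small in $T$.

### 5.2 Messages and packets

In each block $b\le B$, each of the $L$ lanes is assigned fresh symbols $(\mu_p,\mu_1,\mu_2)$. The block is also assigned three *direct* message parts, belonging to $M_0$, $M_1$ and $M_2$. Their alphabet sizes are, respectively,

$$\lceil e^{\lambda TLR_0}\rceil,\qquad\lceil e^{\lambda TLd_1}\rceil,\qquad\lceil e^{\lambda TLd_2}\rceil .$$

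In block $B+1$ all lane symbols are zero. By (4), the message rates are at least $\frac{\lambda B}{B+1}R$. The controller restarts in every block.

The *packet* of block $b\le B$ consists of its direct parts and its corrections. By (4), the logarithm of the number of possible packets is at most

$$\tfrac\lambda2\,TL\log D+O(L).$$

Let $J=\lceil D^{L/2}\rceil$. If $D>1$ and $T$ is large, we can therefore map packets injectively to index sequences

$$(j_{b+1,t})_{t_0\le t<T}\in\{1,\dots,J\}^{T-t_0}.$$

If $D=1$, then (4) shows that there is only one possible packet, so the same holds. In block 1, set all indices to 1.

### 5.3 Transmission

For each block $b$, slot $t\ge t_0$ and index $j\le J$, draw an independent Haar-distributed orthogonal $L\times L$ matrix $O_{b,t}(j)$. This codebook $\mathcal O$ is known to all terminals. The matrix used in slot $(b,t)$ is

$$H_{b,t}=O_{b,t}(j_{b,t})\quad(t\ge t_0),\qquad H_{b,t}=I\quad(t<t_0).$$

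Bold letters denote vectors over the $L$ lanes of a slot. Let $\mathbf Z^{\rm ph}_{k,b,t}$ be the physical noise, and define the virtual noise by

$$\mathbf Z_{k,b,t}=H_{b,t}^{\mathsf T}\mathbf Z^{\rm ph}_{k,b,t}.$$

In each lane the transmitter runs the system of Section 5.1, driven by the virtual noise. It sends $H_{b,t}\mathbf x_{b,t}$, so receiver $k$ observes

$$\mathbf Y_{k,b,t}=H_{b,t}\mathbf x_{b,t}+\mathbf Z^{\rm ph}_{k,b,t}=H_{b,t}\,\mathbf y_{k,b,t}. \tag{9}$$

This encoder is causal. Feedback reveals the noises of all earlier slots. The vector $\mathbf x_{b,t}$ depends only on those noises and the messages, and $j_{b,t}$ is determined by the end of block $b-1$.

**Lemma 4.** *The virtual noise pairs are i.i.d. with the channel's law, and are independent of the messages and $\mathcal O$ jointly. The collection $\mathcal V$ of all messages, virtual noises, virtual inputs, virtual outputs and indices is independent of $\mathcal O$.*

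*Proof.* Condition on $\mathcal O$, the messages, and all physical noises before slot $(b,t)$. This fixes $H_{b,t}$ and all earlier virtual noises.

The current physical noise pair is independent of this conditioning. Its law is invariant when the same orthogonal matrix is applied to both vectors. So the conditional law of the current virtual noise pair is that of $L$ i.i.d. copies of $(Z_1,Z_2)$. Induction over slots gives the first claim.

By Sections 5.1 and 5.2, $\mathcal V$ is a function of the messages and the virtual noises only. This gives the second claim. $\blacksquare$

In particular, all estimates of Section 5.1 apply. Given the messages, the lanes of the virtual system are independent.

### 5.4 Decoding

Receiver $k$ reconstructs its virtual outputs slot by slot. For $t<t_0$ it observes them directly. For $t\ge t_0$ it computes $\hat{\mathbf y}_{k,b,t}$ from its earlier reconstructions, and looks for a unique $j$ with

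$$\big\|O_{b,t}(j)^{\mathsf T}\mathbf Y_{k,b,t}-\hat{\mathbf y}_{k,b,t}\big\|^2\le L(\sigma_k^2+2\delta). \tag{10}$$

It then takes $O_{b,t}(j)^{\mathsf T}\mathbf Y_{k,b,t}$ as its virtual output.

Up to its first error, the receiver uses the true predictions. So an index error implies that, in some slot with $t\ge t_0$, one of the following events occurs for the true virtual quantities:

1. $\|\mathbf y_k-\hat{\mathbf y}_k\|^2>L(\sigma_k^2+2\delta)$.
2. $\|\mathbf y_k\|^2<L(Q+N_k-\delta)$.
3. Event 2 does not occur, and some $j\ne j_{b,t}$ satisfies (10).

Given the messages, each vector in events 1 and 2 has independent Gaussian coordinates with uniformly bounded means and variances. By (7), (8) and Chebyshev's inequality, each of these events has probability $O(1/L)$.

For event 3, condition on $\mathcal V$ and on $H_{b,t}$. By Lemma 4, each $O_{b,t}(j)$ with $j\neq j_{b,t}$ is still Haar distributed. By (9), $O_{b,t}(j)^{\mathsf T}\mathbf Y_{k,b,t}$ is then uniform on the sphere of radius $\|\mathbf y_k\|$, while $\hat{\mathbf y}_k$ is fixed. Lemma 3 and $J-1\le D^{L/2}$ bound the probability of event 3 by

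$$D^{L/2}\left(\frac{\sigma_k^2+2\delta}{Q+N_k-\delta}\right)^{(L-1)/2}.$$

By (6), this is exponentially small in $L$.

There are $O(T)$ slots. So with probability $1-O(T/L)=1-O(1/T)$, each receiver recovers all indices and all of its own virtual outputs. It then knows every packet, and hence every direct part and every correction.

There are $BL=O(T^2)$ lanes carrying symbols, each with a rounding failure probability exponentially small in $T$. Therefore both receivers decode their messages with probability tending to 1.

### 5.5 Power

Rotations preserve norms, so the normalized energy is

$$\frac1n\sum_iX_i^2=\frac1{(B+1)T}\sum_{b,t}\frac{\|\mathbf x_{b,t}\|^2}{L}.$$

Condition on the messages. By (7) and the boundedness of $m$, this has mean $Q+O(1/T)$. Each term $\|\mathbf x_{b,t}\|^2/L$ has variance $O(1/L)$, and hence so does their average. Since $Q<P$, the energy exceeds $nP$ with probability tending to 0.

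Modify the encoder to send zeros from the first moment its next symbol would exceed the budget $nP$. The power constraint now holds surely for every codebook, and the error probability increases by $o(1)$. Finally, fix a codebook whose error probability is at most the average over $\mathcal O$. This proves achievability. $\blacksquare$

## 6. Converse

This is the argument of [1, 2], written out to cover a common message and arbitrary $K$. We prove (2) for $k=2$ without assuming an order between $N_1$ and $N_2$. The case $k=1$ follows by symmetry.

Let $\mathcal G_i=(M_0,M_2,Y_1^{i-1},Y_2^{i-1})$. Fano's inequality, the Gaussian maximum-entropy bound, and the fact that conditioning reduces entropy give

$$n(R_0+R_2)-o(n)\le I(M_0,M_2;Y_2^n)\le\frac n2\log\big(2\pi e(P+N_2)\big)-\sum_ih(Y_{2,i}\mid\mathcal G_i). \tag{11}$$

If $N_0=0$, then $\nu_2=N_2$, and (2) follows from $h(Y_{2,i}\mid\mathcal G_i)\ge h(Z_2)$.

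Suppose $N_0>0$. Put $Y_{0,i}=X_i+Z_{0,i}$ and $h_i=h(Y_{0,i}\mid\mathcal G_i)$. The pair $(Y_{1,i},Y_{2,i})$ is an invertible linear function of $(Y_{0,i},\Delta_i)$, and $\Delta_i$ is independent of $(M_1,\mathcal G_i,Y_{0,i})$. So

$$nR_1-o(n)\le I(M_1;Y_1^n,Y_2^n\mid M_0,M_2)=\sum_i\Big(h_i-\tfrac12\log(2\pi eN_0)\Big). \tag{12}$$

The function $\varphi(x)=\frac12\log(e^{2x}+2\pi e\,\nu_2)$ is increasing and convex. Apply the entropy power inequality to $Y_{2,i}=Y_{0,i}-w_1\Delta_i$ for each value of $\mathcal G_i$, and then apply Jensen's inequality. This gives $h(Y_{2,i}\mid\mathcal G_i)\ge\varphi(h_i)$. By Jensen's inequality again and (12),

$$\frac1n\sum_ih(Y_{2,i}\mid\mathcal G_i)\ge\frac12\log\big(2\pi e(N_0e^{2R_1}+\nu_2)\big)-o(1).$$

Substituting into (11) gives

$$e^{2(R_0+R_2)}\big(N_0e^{2R_1}+\nu_2\big)\le P+N_2,$$

which is (2). The Theorem is proved. $\blacksquare$

## 7. Consequences

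In this section $R_0=0$.

**Corollary 1 (sum capacity).** *Suppose $N_0,\nu_1,\nu_2>0$, and let $x$ be the positive root of*

$$N_0(1+x/\nu_1)(1+x/\nu_2)+x=P+N_0 .$$

*The unique rate pair of maximal sum is $R_k=C(x/\nu_k)$, $k=1,2$. Both inequalities in (2) are equalities there.*

*Proof.* For a pair in the region, put $y=\max_k\nu_k(u_k-1)$. Then

$$u_1u_2\le\min\big\{(1+y/\nu_1)(1+y/\nu_2),\ 1+(P-y)/N_0\big\}.$$

The first expression strictly increases in $y$, the second strictly decreases, and they agree at $y=x$. Their common value is attained exactly when $\nu_1(u_1-1)=\nu_2(u_2-1)=x$. $\blacksquare$

Taking $N_0=\nu_1=\nu_2=N/2$ gives (3). As $P\to0$, (3) is asymptotic to $2P/(3N)$, compared with $P/(2N)$ without feedback. So on this channel feedback multiplies the minimum energy per bit by exactly $3/4$.

**Corollary 2 (linear feedback is suboptimal).** *For independent noises and all $P,N_1,N_2>0$, the linear-feedback sum capacity is strictly smaller than the sum capacity.*

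*Proof.* By [6], the linear-feedback region consists of the nonnegative pairs for which there are $P_1,P_2\ge0$ with $P_1+P_2=P$, and $\rho\in[0,1]$, such that

$$u_k-1\le\frac{(1-\rho^2)P_k}{N_k}\quad(k=1,2),\qquad u_1u_2-1\le\frac{P_1}{N_1}+\frac{P_2}{N_2}+2\rho\sqrt{\frac{P_1P_2}{N_1N_2}} .$$

This set is compact, so it suffices to show that it omits the pair in Corollary 1.

Put $\alpha_1=\sqrt{P_1/N_2}$ and $\alpha_2=\sqrt{P_2/N_1}$. For independent noises, $1/N_0=1/N_1+1/N_2$ and $\nu_1/N_0=N_1/N_2$. Hence every pair in the linear region satisfies

$$\frac P{N_0}-(u_1u_2-1)\ge\alpha_1^2+\alpha_2^2-2\rho\alpha_1\alpha_2\ge\frac{\nu_1(u_1-1)}{N_0}+(\alpha_2-\rho\alpha_1)^2 .$$

Equality in (2) for $k=1$ therefore forces $\alpha_2=\rho\alpha_1$. By symmetry, equality for $k=2$ forces $\alpha_1=\rho\alpha_2$. Since $P>0$, the two together force $\rho=1$. Then $R_1=R_2=0$, which is not the pair in Corollary 1. $\blacksquare$

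This answers, in the negative, the optimality question left open in [6].

**Corollary 3 (perfectly correlated noises).** *If $K^2=N_1N_2$ and $V>0$, the capacity region is the rectangle $R_k\le C(P/N_k)$, $k=1,2$.*

*Proof.* Set $N_0=0$ in (2). $\blacksquare$

In this case both users attain their single-user capacities simultaneously, at every power. This sharpens the prelog-two result of [7] to an exact statement.
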